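\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}{Claim}
\newtheorem*{introThm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{assumption}[lemma]{Assumption}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Th}{Th}
\newcommand{\str}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
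\newcommand{\eq}{\mathrm{eq}}

\title[Fusion without definable multiplicity]{The failure of Hrushovski's fusion without definable multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any two countable strongly minimal theories with the definable multiplicity property have a common strongly minimal expansion, their fusion. We show that the hypothesis cannot be removed: there is a strongly minimal set in a finite language that cannot be fused with any algebraically closed field or vector space. We also show that not every uncountably categorical structure is interpretable in a strongly minimal set.
\end{abstract}

\maketitle

\section{Introduction}

An uncountably categorical structure is controlled by a strongly minimal set, and Zilber's conjecture predicted that the geometry of this set is trivial, linear, or algebraic. Hrushovski's ab initio construction \cite{Hns} showed that there are other geometries. His \emph{fusion} construction \cite{Hfus} showed that strongly minimal sets can moreover be superimposed on one another. Recall that a theory of finite and definable Morley rank has the \emph{definable multiplicity property} (DMP) if Morley degree is definable in families. The fusion theorem states that if $T_1$ and $T_2$ are strongly minimal theories with DMP, in disjoint countable languages, then $T_1\cup T_2$ has a strongly minimal completion. This answered, for theories with DMP, Cherlin's question on the existence of maximal strongly minimal sets.

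The method suggests that strongly minimal sets are as complicated as arbitrary structures of finite definable rank, and under DMP this is so. Hasson \cite{Has} proved that every structure of finite Morley rank with DMP is interpretable in a strongly minimal set, and Ziegler \cite{Zie} extended the fusion theorem to such structures.

In all of these proofs DMP is used in the collapse, and it is often viewed as a technical requirement (see, e.g., the introduction of \cite{HM}). It is known not to be automatic. Hrushovski \cite{Hfus} gave a finite cover of a vector space without DMP, and Hasson and Hrushovski \cite{HH} gave a strongly minimal set that is not even a finite cover of one with DMP. Hasson \cite{Has} constructed an almost strongly minimal structure having no rank preserving expansion with DMP, and asked whether it is interpretable in a strongly minimal set. These examples show that the hypothesis of the theorems can fail. To our knowledge, it has remained open whether their conclusions can.

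Hasson and Mermelstein \cite{HM} and Mermelstein \cite{Mer} study the quasi-order of reduction below Hrushovski's constructions. Here we look upward in that order, and find an obstruction to the existence of expansions, whatever method is used to build them.

\subsection{Structure and results}

Section \ref{general} deals with an arbitrary uncountably categorical structure interpreting a field $K$. By counting points on hyperplane sections, we attach a definable multiplicity to each point of a curve mapping to $K^m$. If an automorphism fixes the point and permutes the components of the curve in cycles of length $\ell$, then $\ell$ divides the multiplicity. We then define \emph{crossed $G$-covers} of $K^3$, for a finite group $G$. In a crossed cover such points are dense, so the divisibility passes to a generic point. This forces the ambient structure to have automorphisms that fix $K$ and move the cover (Proposition \ref{key}).

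In Section \ref{constructions} we construct crossed covers, and by varying $G$ we obtain the main theorem. Groups and fields may carry additional structure, and interpretations need not preserve rank.

\begin{introThm}\leavevmode
\begin{enumerate}
\item There is a strongly minimal structure $\str D$, in a finite language, which is interpretable neither in a strongly minimal group nor in a field of finite Morley rank. In particular, $\Th(\str D)$ has no common strongly minimal expansion with the theory of an algebraically closed field or of an infinite vector space.
\item There is an almost strongly minimal structure, in a finite language, which is not interpretable in any strongly minimal structure.
\item There is an uncountably categorical structure, in a countable language, which is not interpretable in any almost strongly minimal structure.
\end{enumerate}
\end{introThm}

Thus DMP cannot be dropped from Hrushovski's theorem or from Hasson's. The first two examples come from the two groups of order six: $\str D$ is a $\Z/6\Z$-cover of a strongly minimal field, and the structure in (2) is an $S_3$-cover of $\mathbb C^3$. It also follows from the proof that no strongly minimal structure, in a language of any size, interprets all strongly minimal structures with a finite language.

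The idea of violating DMP by a finite cover that splits over infinitely many special parameters is Hrushovski's \cite{Hfus}, and the earlier result closest to ours is the example of \cite{Has}. The multiplicity is modeled on the classical formula for the degree of a curve projected from one of its points. The only amalgamation result we use is the fusion theorem itself, which supplies the base of $\str D$.

\medskip
We do not decide Hasson's question for his particular structure. We also leave open whether any \emph{two} strongly minimal structures are interpretable in a third, and Cherlin's question for theories without DMP.

\section{Covers of a field in an uncountably categorical structure}
\label{general}

Structures have one sort, and finitely many sorts are identified with their disjoint union. We call $\str A$ \emph{interpretable} in $\str M$ if some model of $\Th(\str A)$ is interpretable, with parameters, in some model of $\Th(\str M)$. A structure is \emph{almost strongly minimal} if, after finitely many parameters are named, every model of its theory lies in the algebraic closure of a fixed $\emptyset$-definable strongly minimal set. In a countable language this implies uncountable categoricity.

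\begin{fact}[{\cite[Chapters 2 and 3]{Poi}, \cite{Wag}}]
\label{fields}
An infinite field of finite Morley rank is algebraically closed and almost strongly minimal. It has Morley degree $1$, has no infinite proper definable subring, and eliminates imaginaries.
\end{fact}

\begin{assumption}
\label{setting}
The structure $\str M$ is an uncountable, hence saturated, model of a countable uncountably categorical theory. The elements of a countable $\str M_0\prec\str M$ are named by constants. If $\str M$ is almost strongly minimal, they include parameters witnessing this. Finally, $K$ is a field of characteristic $0$, $\emptyset$-definable in $\str M^{\eq}$.
\end{assumption}

We work in $\str M^{\eq}$, where Morley rank is finite, additive and definable \cite[Chapter 1]{Pil}.

\begin{notation}
We write $\rk$ for Morley rank, and put $r=\rk K$. For a countable set $A$, let $\Gamma_A$ be the group of automorphisms of $\str M$ fixing $K\cup A$ pointwise, and let $\Gamma=\Gamma_\emptyset$. Note that $\Gamma_A$ is normal in $\Aut(\str M/A)$.
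\end{notation}

A tuple of $K^m$ is \emph{generic} over $A$ if its rank over $A$ is $mr$. By Fact \ref{fields} all such tuples have the same type over $A$. By definability of rank, first-order formulas are closed under the quantifier ``for generic $c\in K^m$''.

\begin{lemma}
\label{galois}
An element fixed by $\Gamma_A$ is interdefinable over $A$ with a tuple from $K$.
\end{lemma}

\begin{proof}
The set $K$ is stably embedded, so such an element $b$ lies in $\dcl(K\cup A)$ \cite[Appendix]{CH}. Write $b=f(w)$, with $w\in K^m$ and $f$ an $A$-definable function on $K^m$. The set $f^{-1}(b)$ is definable in the structure induced on $K$, so by Fact \ref{fields} it has a code in $K$. This code is as required.
\end{proof}

We do not assume that $r=1$. The next lemma replaces the fact that an infinite definable subset of a strongly minimal set is generic.

\begin{lemma}
\label{dense}
A definable subset of $K$ containing a coset of $\Z$ has rank $r$. Consequently, a definable subset of $K$ of rank $r$ meets every coset of $\Z$.
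\end{lemma}

\begin{proof}
Choose a definable $Z$ with $\Z\subseteq Z\subseteq K$, of least rank and then least degree. It suffices to show $\rk Z=r$. The set
\[
H=\{a\in K:\rk(Z\mathbin{\triangle}(Z+a))<\rk Z\}
\]
is a definable additive subgroup, and $1\in H$ because $\Z\subseteq Z\cap(Z+1)$. The definable ring $\{a:aH\subseteq H\}$ is infinite, so it is $K$, and hence $H=K$. All fibers of subtraction $Z^2\to K$ therefore have rank $\rk Z$, so $2\rk Z=\rk Z+r$. For the second statement, apply the first to the complement and recall that $K$ has degree $1$.
\end{proof}

\begin{lemma}
\label{bounded}
Suppose $\str M$ is almost strongly minimal. Then:
\begin{enumerate}[(i)]
\item The orbits of $\Gamma$ on $M$ have bounded finite size, so $\Gamma$ has finite exponent. The orbit of $a$ is definable over $a$.
\item $\Gamma$ fixes pointwise every infinite field $L$ that is $\emptyset$-definable in $\str M^{\eq}$.
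\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $S$ be $\emptyset$-definable and strongly minimal with $M\subseteq\acl(S)$. Take a non-algebraic $y\in K$, and a shortest tuple $\bar b a$ from $S$ with $y\in\acl(\bar ba)$. This tuple is independent, and by exchange $a\in\acl(\bar by)$. Hence for some $\varphi$ and $n$,
\[
\exists y'\in K\,\bigl(\varphi(a,y',\bar b)\wedge\exists^{\le n}z\,\varphi(z,y',\bar b)\bigr).
\]
As $\tp(\bar b/M_0a)$ is finitely satisfiable in $M_0$, we may replace $\bar b$ here by a tuple from $M_0$. So $a\in\acl(K)$, whence $S\subseteq\acl(K)$ and $M\subseteq\acl(K)$. Compactness gives the uniform bound. Since $\Gamma$ is normal, the finite set $\Gamma a$ is invariant under $\Aut(\str M/a)$ for every $a\in M$, and so is definable over $a$.

(ii) An element of $\Gamma$ induces an automorphism of finite order of the algebraically closed field $L$. It fixes the square roots of $-1$, as these lie in $M_0^{\eq}$. By the Artin--Schreier theorem it is the identity on $L$.
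\end{proof}

\subsection{Multiplicities}

\begin{definition}
Let $X$ be a definable set of rank at most $r$, let $\iota:X\to K^m$ be definable with finite fibers, and let $v\in K^m$. Take $(c,c_0)\in K^m\times K$ generic over $v$ and the parameters of $X$ and $\iota$. With $\cdot$ denoting the dot product, define
\begin{align*}
\deg(X,\iota)&=|\{q\in X: c\cdot\iota(q)=c_0\}|,\\
\deg_v(X,\iota)&=|\{q\in X: \iota(q)\ne v,\ c\cdot\iota(q)=c\cdot v\}|,\\
\mult_v(X,\iota)&=\deg(X,\iota)-\deg_v(X,\iota).
\end{align*}
\end{definition}

By uniqueness of the generic type, the two counts do not depend on $(c,c_0)$, and do not change when an automorphism is applied to $(X,\iota,v)$. They are additive over finite definable partitions of $X$. If $(X,\iota,v)$ varies in a definable family, then for fixed integers $d,d'$ the condition ``$\deg=d$ and $\deg_v=d'$'' is definable.

\begin{lemma}
\label{mult}
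Let $X$ and $\iota$ as above be definable over a finite set $A$.
\begin{enumerate}[(i)]
\item Both $\deg(X,\iota)$ and $\deg_v(X,\iota)$ are finite, and both vanish if $\rk X<r$.
\item If $p\in X$, $\rk(p/A)=r$ and $v=\iota(p)$, then $\mult_v(X,\iota)=|\iota^{-1}(v)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $q$ is counted by $\deg$, then $\rk(cc_0/Aq)\le mr$, and so
\[
(m+1)r+\rk(q/Acc_0)=\rk(qcc_0/A)\le\rk(q/A)+mr.
\]
Thus $\rk(q/A)=r$ and $q\in\acl(Acc_0)$. If $q$ is counted by $\deg_v$, then $c$ satisfies a non-trivial linear equation over $Avq$, so $\rk(c/Avq)\le(m-1)r$. The same computation gives $\rk(q/Av)=r$ and $q\in\acl(Avc)$. By saturation, both sets are finite.

(ii) Take $c$ generic over $Ap$ and put $c_0=c\cdot v$. The set $\{q\in X:c\cdot\iota(q)=c_0\}$ contains $p$ and has exactly $\deg_v(X,\iota)+|\iota^{-1}(v)|$ elements. Hence $p\in\acl(Acc_0)$, and $\rk(cc_0/A)=\rk(cp/A)=(m+1)r$. So $(c,c_0)$ is generic over $A$, and the same set has $\deg(X,\iota)$ elements.
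\end{proof}

\begin{example}
Let $X\subseteq K^2$ be given by $y^2=sx^2$ with $s\neq 0$, and let $\iota$ be the inclusion. Then $X$ consists of two lines, exchanged by $\sqrt s\mapsto-\sqrt s$, which cross at the origin. The multiplicity is $2$ at the origin and $1$ at a generic point. Since multiplicity is definable, such crossings cannot be dense in the total space of a definable family of curves in $K^m$. The next definition describes a family of curves in which they are dense.
\end{example}

\subsection{Crossed covers}

Let $G$ be a finite group. For every prime $\ell$ dividing $|G|$, fix $g_\ell\in G$ of order $\ell$.

\begin{definition}
\label{crossed}
A \emph{crossed $G$-cover} consists of the following data, where $\ell$ ranges over the primes dividing $|G|$: an algebraically closed field $K$ of characteristic $0$, with constants for $i=\sqrt{-1}$ and for primitive $\ell$-th roots of unity $\zeta_\ell$; a set $N$ with an action of $G\times\Z^2$; a surjection $\pi:N\to K^3$; and maps $\theta_\ell:K^\times\times K\to N$. We require:
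\begin{enumerate}[(C1)]
\item $G$ preserves each fiber $N_u=\pi^{-1}(u)$ and acts regularly on it.
\item $\pi((n_1,n_2)q)=\pi(q)+(n_1+n_2i,\,0,\,n_2)$ for $(n_1,n_2)\in\Z^2$.
\item $\pi(\theta_\ell(t,x))=(1/\ell,\,t^\ell,\,x)$.
\item $\theta_\ell(\zeta_\ell t,x)=g_\ell\,\theta_\ell(t,x)$ if $x\ne0$, whereas $\theta_\ell(\zeta_\ell t,0)=\theta_\ell(t,0)$.
\end{enumerate}
\end{definition}

The action is given by function symbols for generators, so these are first-order conditions in a finite language. We regard $N$ as the family of curves
\[
X_{k,s}=\pi^{-1}(\{(k,s)\}\times K).
\]

\begin{prop}
\label{key}
Under Assumption \ref{setting}, suppose that a crossed $G$-cover with field $K$ is $\emptyset$-definable in $\str M^{\eq}$. Let $u=(k,s,x)\in K^3$ be generic and let $p\in N_u$. Then every prime $\ell$ dividing $|G|$ divides the size of the orbit of $p$ under $\Gamma_{\acl(k)}$.
\end{prop}

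\begin{proof}
Put $A=\acl(k)$, $Q=\Gamma_Ap\subseteq N_u$ and $e=|Q|$.

\begin{claim}
There are a $\emptyset$-definable family of maps $\iota_{a'}:N\to K^m$, all with finite fibers, and a parameter $a\in A$, such that $Q$ is a fiber of $\iota_a$.
\end{claim}

\begin{proof}
The code of $Q$ is fixed by $\Gamma_A$, and by normality also by $\Aut(\str M/Ap)$. By Lemma \ref{galois} it is interdefinable over $A$ with a tuple $w$ from $K$, and $w\in\dcl(Ap)$. Choose $a\in A$, a total $\emptyset$-definable function $f$ with values in a power of $K$, and a formula $\varphi$, such that $w=f(a,p)$ and $Q=\varphi(N,a,w)$. Define
\[
\iota_{a'}(q)=(\pi(q),f(a',q),\epsilon),
\]
where $\epsilon\in\{0,1\}$ is the truth value of $\varphi(q,a',f(a',q))$. The map $\iota_a$ is constant on $Q$, since $\Gamma_A$ fixes $a$ and $K$. Conversely, $\iota_a(q)=\iota_a(p)$ implies $\varphi(q,a,w)$.
\end{proof}

Let $d=\deg(X_{k,s},\iota_a)$, and let $\psi(a',k',x')$ be a formula over $\emptyset$ expressing:
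\begin{quote}
for generic $s'\in K$ we have $\deg(X_{k',s'},\iota_{a'})=d$, and there is $q\in N_{(k',s',x')}$ with $\mult_{\iota_{a'}(q)}(X_{k',s'},\iota_{a'})=e$.
\end{quote}
Since $s$ is generic over $akx$ and $\rk(p/aks)=r$, Claim 1 and Lemma \ref{mult}(ii) give $\psi(a,k,x)$.

We now specialize twice, using Lemma \ref{dense}. As $x$ is generic over $ak$, the set $\psi(a,k,K)$ has rank $r$, so it contains an integer $n_2$. The $\emptyset$-definable set $\{k':\exists a'\,\psi(a',k',n_2)\}$ contains the generic element $k$, so it contains $k_0=1/\ell+n_1+n_2i$ for some integer $n_1$. As $\str M_0\prec\str M$, there is $a_0\in M_0^{\eq}$ with $\psi(a_0,k_0,n_2)$. Write $\iota=\iota_{a_0}$; this map is $\emptyset$-definable.

Let $t\in K$ be generic. Then $t^\ell$ is generic too, so there is $q$ over $(k_0,t^\ell,n_2)$ such that, for $v=\iota(q)$,
\[
\mult_v(X_{k_0,t^\ell},\iota)=e.
\]
Put $\theta(t,y)=(n_1,n_2)\theta_\ell(t,y)$, a point over $(k_0,t^\ell,y+n_2)$. The curve $X_{k_0,t^\ell}$ is the disjoint union of the finite set $G\theta(t,0)$, which contains $q$, and the sets
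\[
Y_h=\{h\theta(t,y):y\in K^\times\},\qquad h\in G.
\]
By additivity and Lemma \ref{mult}(i), $e=\sum_{h\in G}\mult_v(Y_h,\iota)$.

Since $\zeta_\ell t$ is generic, some $\tau\in\Aut(\str M)$ sends $t$ to $\zeta_\ell t$. By (C4), $\tau$ fixes $q$, and hence $v$, while $\tau(Y_h)=Y_{hg_\ell}$. So $\mult_v(Y_h,\iota)$ depends only on the coset $h\langle g_\ell\rangle$, and $\ell$ divides $e$.
\end{proof}
\setcounter{claim}{0}

\subsection{Obstructions to interpretation}

\begin{remark}
\label{reduction}
Suppose a strongly minimal structure, an almost strongly minimal structure, or a field of finite Morley rank interprets each of countably many crossed covers. Then so does a reduct of the same kind in a countable language. Pass to an uncountable model of that reduct, and name a countable elementary substructure containing parameters for the interpretations. Now all the covers are $\emptyset$-definable, and Assumption \ref{setting} holds for the field of each. We make this reduction in the three proofs below.
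\end{remark}

\begin{prop}
\label{nofield}\leavevmode
\begin{enumerate}[(i)]
\item A field of finite Morley rank interprets no crossed $G$-cover with $G\ne1$.
\item An almost strongly minimal structure interprets a crossed $\Z/\ell\Z$-cover for only finitely many primes $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) If $\str M$ is a field, then $\Gamma$ is trivial by Lemma \ref{bounded}(ii). This contradicts Proposition \ref{key}.

(ii) By Lemma \ref{bounded}(ii), the fields of all these covers determine the same group $\Gamma$. By Proposition \ref{key} and Cauchy's theorem, each of the primes in question divides the exponent of $\Gamma$, which is finite.
\end{proof}

\begin{prop}
\label{nogroup}
No strongly minimal group interprets a crossed $\Z/6\Z$-cover.
\end{prop}

\begin{proof}
Suppose $\str M$ is such a group. It is abelian by Reineke's theorem \cite[Chapter 3]{Poi}, and we write it additively. Let $\ell\in\{2,3\}$. As in the last proof, $\ell$ divides the exponent of $\Gamma$, so there is $\gamma\in\Gamma$ of order $\ell$. Then $\phi(z)=\gamma z-z$ is a non-zero endomorphism of the group $M$, vanishing on $M_0$.

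We check that $b=\phi(z)$ lies in $M_0$ for every $z\notin M_0$. By Lemma \ref{bounded}(i), a formula $E(z,y)$ defines the finite orbit $\Gamma z$. By conjugacy, the same formula defines the orbit of every non-algebraic element. For $z'\in z+M_0$ we have $\gamma z'=z'+b$. So $E(z',z'+b)$ holds for infinitely many $z'$, and therefore for $z'$ generic over $b$. For such $z'$ we get $b\in\acl(z')$, and independence gives $b\in M_0$.

It follows that $z=\gamma^\ell z=z+\ell\phi(z)$ for all $z$, so $\phi$ vanishes on $\ell M$. Then $\ell M$ is a proper definable subgroup, hence finite. The kernel of multiplication by $\ell$ is therefore infinite, and so is all of $M$. This cannot hold for both $\ell=2$ and $\ell=3$.
\end{proof}

In an arbitrary strongly minimal structure $\Gamma$ can be large. However, it acts on imaginaries through its finite orbits on $M$, and each of these has rank at most $1$. For $S_3$ this is too restrictive.

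\begin{prop}
\label{nosm}
No strongly minimal structure interprets a crossed $S_3$-cover.
\end{prop}

\begin{proof}
Suppose $\str M$ does. Let $u=(k,s,x)$ be generic and let $p\in N_u$. The permutations of $N_u$ commuting with $G=S_3$ form a group $H\cong S_3$ acting regularly, and $\Gamma$ acts on $N_u$ through $H$. By Proposition \ref{key}, $\Gamma_{\acl(k)}$ is transitive on $N_u$.

\begin{claim}
There is a tuple $o$, enumerating the $\Gamma$-orbit of an element of $M\setminus M_0$, such that $\Gamma_o$ is not transitive on $N_u$.
\end{claim}

\begin{proof}
Choose $a_1,\dots,a_n\in M\setminus M_0$ with $p\in\dcl(a_1,\dots,a_n)$, and let $o_j$ enumerate $\Gamma a_j$. Each $\Gamma_{o_j}$ is normal in $\Gamma$. So the iterated commutator subgroup
\[
[\Gamma_{o_1},[\Gamma_{o_2},\dots[\Gamma_{o_{n-1}},\Gamma_{o_n}]\dots]]
\]
is contained in every $\Gamma_{o_j}$, and fixes $p$. If every $\Gamma_{o_j}$ mapped onto $H$, then the image of this subgroup would contain $A_3$, since $[S_3,S_3]=[S_3,A_3]=A_3$. This is impossible, as $H$ acts regularly.
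\end{proof}

\begin{claim}
$o\in\acl(k)$.
\end{claim}

\begin{proof}
Let $Q=\Gamma_op$. By Lemma \ref{galois}, $Q=\varphi(N,o,w)$ for some formula $\varphi$ and tuple $w$ from $K$. As $Q\ne N_u$, there is $\gamma\in\Gamma$ with $Q\not\subseteq\gamma Q$. We have $\gamma o=o^\alpha$ for a permutation $\alpha$ of the coordinates, so $\gamma Q=\varphi(N,o^\alpha,w)$. By Lemma \ref{bounded}(i), $\rk(o)=1$. Since a model is named, $o$ lies in a $\emptyset$-definable strongly minimal set $O$. Let $\eta(k',o')$ state that $o'\in O$ and that
\[
\varphi(q,o',w')\wedge\neg\varphi(q,(o')^\alpha,w')
\]
holds for some tuple $w'$ from $K$ and some $q\in\pi^{-1}(\{k'\}\times K^\times\times K)$. Then $\eta(k,o)$ holds.

Let $k'\in\frac12+\Z$. By (C1)--(C3), $\Gamma$ fixes every point of $\pi^{-1}(\{k'\}\times K^\times\times K)$. If $o'\in O$ is not algebraic, then $o'=\beta o$ for an automorphism $\beta$, and $\beta\gamma\beta^{-1}\in\Gamma$ sends $o'$ to $(o')^\alpha$. This automorphism fixes all candidates for $q$ and $w'$, so $\eta(k',o')$ fails. Thus $\eta(k',O)$ is finite.

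The set of $k'$ for which $\eta(k',O)$ is finite is $\emptyset$-definable, and by Lemma \ref{dense} it has rank $r$. Hence it contains $k$.
\end{proof}

By Claim 2, $\Gamma_o$ contains the transitive group $\Gamma_{\acl(k)}$, contradicting Claim 1.
\end{proof}
\setcounter{claim}{0}

\section{Varying the group in a crossed cover}
\label{constructions}

We now drop Assumption \ref{setting}, and construct structures to which the three obstructions apply. Our aim is the following.

\begin{theorem}
\label{main}\leavevmode
\begin{enumerate}
\item There is a strongly minimal structure $\str D$, in a finite language, which is interpretable neither in a strongly minimal group nor in a field of finite Morley rank. In particular, $\Th(\str D)$ has no common strongly minimal expansion with the theory of an algebraically closed field or of an infinite vector space.
\item There is an almost strongly minimal structure, in a finite language, which is not interpretable in any strongly minimal structure.
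\item There is an uncountably categorical structure, in a countable language, which is not interpretable in any almost strongly minimal structure.
\end{enumerate}
\end{theorem}

\subsection{Covers of a pure field}

A crossed cover adds no structure to its field, as the next lemma shows.

\begin{lemma}
\label{lift}
Let $G$ be a finite group.
\begin{enumerate}[(i)]
\item Over any algebraically closed field $K$ of characteristic $0$, the $G$-set $K^3\times G$ can be made into a crossed $G$-cover.
\item Given two crossed $G$-covers, every isomorphism $f$ between their fields that respects the constants lifts to an isomorphism of the covers. If the covers coincide and $f$ fixes an algebraically closed subfield $K_0$ pointwise, the lift can be chosen to be the identity over $K_0^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Z^2$ act on the factor $K^3$ as in (C2). For each $\ell$ and each $s\ne0$ choose an $\ell$-th root $t_s$ of $s$. Let $\theta_\ell(\zeta_\ell^jt_s,x)$ be $((1/\ell,s,x),g_\ell^j)$ if $x\ne0$, and $((1/\ell,s,0),1)$ if $x=0$.

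(ii) The group $\Z^2$ acts freely on $K^3$. As $\ell$, $s\neq0$ and $x$ vary, the points $(1/\ell,s,x)$ lie in distinct orbits. Extend them to a set of orbit representatives. Over these points define the lift by
\[
h\theta_\ell(t,x)\mapsto h\theta'_\ell(f(t),f(x)),\qquad h\in G,
\]
where $\theta'_\ell$ belongs to the second cover. This is well defined by (C4). Over any other representative $u$, choose a $G$-equivariant bijection onto the fiber over $f(u)$. Extend by $\Z^2$-equivariance.

For the last statement, note that $K_0^3$ is a union of $\Z^2$-orbits, and that the displayed map is the identity over $K_0^3$. Choose the identity over the remaining representatives in $K_0^3$.
\end{proof}

Let $\str N_G$ be a crossed $G$-cover of $\mathbb C$, with no further structure.

\begin{corollary}
\label{asm}
$\str N_G$ is almost strongly minimal.
\end{corollary}

\begin{proof}
Work in an $\aleph_1$-saturated model. Any finite set of parameters lies in $K_0\cup\pi^{-1}(K_0^3)$ for a countable algebraically closed subfield $K_0$. By Lemma \ref{lift}, all elements of $K\setminus K_0$ are conjugate over these parameters. So every definable subset of $K$ is countable or co-countable, and by saturation finite or cofinite. Thus $K$ is strongly minimal, and $N\subseteq\acl(K)$.
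\end{proof}

If we allow infinite fibers, then one structure can accommodate all primes.

\begin{lemma}
\label{uc}
There is an uncountably categorical structure $\str U$, in a countable language, which interprets a crossed $\Z/\ell\Z$-cover for every prime $\ell$.
\end{lemma}

\begin{proof}
Consider the first-order theory of the following data:
\begin{itemize}
\item an algebraically closed field $K$ of characteristic $0$, with the algebraic numbers named;
\item a surjection $L\to K^4$, with an action of $K^\times$ on $L$ that is regular on each fiber;
\item for each prime $\ell$, a subset $N_\ell\subseteq L$ consisting of one orbit of $\langle\zeta_\ell\rangle$ in each fiber over $\{\ell\}\times K^3$, with maps making it a crossed $\langle\zeta_\ell\rangle$-cover for this action and projection.
\end{itemize}
By Lemma \ref{lift}(i) there is a model $\str U$ with $L=K^4\times K^\times$. Two models of the same uncountable cardinality have an isomorphism $f$ between their fields that respects the constants. Lift $f$ to each $N_\ell$ by Lemma \ref{lift}(ii). In every fiber meeting no $N_\ell$, choose a point and send it to any point of the corresponding fiber. Extend by $\lambda q\mapsto f(\lambda)f(q)$ for $\lambda\in K^\times$. This is well defined since $f$ respects the roots of unity, and it is an isomorphism.
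\end{proof}

\subsection{Strongly minimal covers}

When $G$ is abelian, a $G$-cover of $K^3$ can be encoded in a $G$-cover of $K$, by writing each fiber as a sum of several fibers over points of $K$. This resembles Kolmogorov's representation of functions of several variables through sums of functions of one variable. It requires additional structure on the field, and we first state what we need of that structure.

\begin{definition}
\label{sparse}
Let $T$ be a strongly minimal theory and let $J$ be a positive integer. A $\emptyset$-definable map $F$, assigning to each triple a set of $J$ elements, is \emph{sparse} if the following holds whenever $\str B_0\prec\str B\models T$. For every finite non-empty $W\subseteq B^3\setminus B_0^3$ there is $u\in W$ such that at least two elements of $F(u)$ lie outside
\[
B_0\cup\bigcup\{F(u'):u'\in W,\ u'\ne u\}.
\]
\end{definition}

In Lemma \ref{exists} we will find a strongly minimal field of characteristic $0$, in a finite language, with a sparse map. Until then, fix such a field $\str B$ and map $F$. Fix also a finite abelian group $G$, written additively, and name in $\str B$ the constants of Definition \ref{crossed}.

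The next lemma is the unique neighbor argument familiar from expander codes \cite{SS}. It holds in every model of $\Th(\str B)$.

\begin{lemma}
\label{solve}
Let $\str B_0\prec\str B$, $b\in B$ and $\varepsilon:B^3\setminus B_0^3\to G$. There is $\lambda:B\to G$, vanishing on $B_0\cup\{b\}$, such that $\varepsilon(u)=\sum_{y\in F(u)}\lambda(y)$ for all $u\in B^3\setminus B_0^3$.
\end{lemma}

\begin{proof}
By compactness of $G^B$, it suffices to satisfy the equations indexed by a finite set $W$. We use induction on $|W|$. Take $u\in W$ as in Definition \ref{sparse}, and solve the equations for $W\setminus\{u\}$. Some $y\in F(u)$ lies outside $B_0\cup\{b\}$ and occurs in none of those equations. Adjust $\lambda(y)$ to satisfy the equation for $u$.
\end{proof}

\begin{definition}
We define a structure $\str D_G$ with universe $D=B\times G$ in two steps. Let $\rho:D\to B$ be the projection. First, give $D$ the action of $G$, and the pullbacks under $\rho$ of the basic relations of $\str B$, treating functions and constants as relations. This interprets $\str B$ as $D/G$.

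It also interprets the set $N$ of pairs $(u,\xi)$, where $u\in B^3$ and $\xi:F(u)\to D$ is a section of $\rho$, modulo
\[
(u,\xi)\sim(u,\xi')\iff\sum_{y\in F(u)}(\xi(y)-\xi'(y))=0.
\]
Here the difference of two points in a fiber of $\rho$ is an element of $G$. The group $G$ acts on $N$ by translating any one value of $\xi$, and the action is regular on the fibers of the projection $\pi:N\to B^3$. So $N$ is isomorphic to $B^3\times G$ as a $G$-set over $B^3$, and by Lemma \ref{lift}(i) we can make it into a crossed $G$-cover.

Second, add to $D$ the pullbacks of the graphs of the maps $\theta_\ell$ and of the two generators of $\Z^2$.
\end{definition}

The language of $\str D_G$ is finite, and $\str D_G$ interprets a crossed $G$-cover. In any model of its theory, a permutation is an automorphism if it commutes with $G$ and induces automorphisms of $\str B$ and of the crossed cover $N$.

\begin{prop}
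\label{sm}
$\str D_G$ is strongly minimal.
\end{prop}

\begin{proof}
Pass to an $\aleph_1$-saturated model, keeping the notation $D$, $B$, $N$. Let $D_0$ be a countable elementary substructure. As in Corollary \ref{asm}, it is enough to show that any $z,z'\in D\setminus D_0$ are conjugate over $D_0$.

The set $B_0=\rho(D_0)$ is an elementary substructure of $\str B$, and $D_0=\rho^{-1}(B_0)$. Note that $F(u)\subseteq B_0$ for $u\in B_0^3$. Since $\str B$ is strongly minimal, some $f\in\Aut(\str B/B_0)$ sends $\rho(z)$ to $\rho(z')$. We lift $f$ in two ways. By Lemma \ref{lift}(ii), it lifts to an automorphism $f_N$ of the crossed cover that is the identity over $B_0^3$. It also lifts to a $G$-equivariant permutation $f_D$ of $D$ that is the identity on $D_0$ and sends $z$ to $z'$.

Let $f_*$ be the permutation of $N$ induced by $f_D$. Both $f_*$ and $f_N$ are $G$-equivariant lifts of $f$, and $G$ is abelian. So there is $\varepsilon:B^3\to G$, vanishing on $B_0^3$, with
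\[
f_N(q)=\varepsilon(\pi(q))+f_*(q)\qquad\text{for all }q\in N.
\]
Take $\lambda$ as in Lemma \ref{solve}, with $b=\rho(z)$. The permutation $d\mapsto\lambda(\rho(d))+f_D(d)$ of $D$ commutes with $G$, induces $f$ on $B$, and induces $f_N$ on $N$. Hence it is an automorphism. It fixes $D_0$ pointwise and sends $z$ to $z'$.
\end{proof}

It remains to produce a sparse map. We use the fusion theorem together with its predimension inequality.

\begin{fact}[\cite{Hfus}; see also \cite{BMZ}]
\label{fusion}
Let $T_1$, $T_2$ be strongly minimal theories with DMP in disjoint countable languages. Then $T_1\cup T_2$ has a strongly minimal completion in whose models every finite set $A$ satisfies $\rk_1(A)+\rk_2(A)\ge|A|$, where $\rk_j$ is rank in the sense of $T_j$.
\end{fact}

\begin{lemma}
\label{exists}
There is a strongly minimal field of characteristic $0$, in a finite language, with a sparse map.
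\end{lemma}

\begin{proof}
Apply Fact \ref{fusion} to $T_1=\mathrm{ACF}_0$ and the theory $T_2$ of a permutation $\sigma$ with no finite cycles. The first has DMP by \cite{Hfus}, and the second by quantifier elimination. Write $\td$ for transcendence degree. For a finite set $P$, the set $A=P\cup\sigma P$ meets at most $|A|-|P|$ orbits of $\sigma$, so $\rk_2(A)\le|A|-|P|$. Therefore, in every model $\str B$ of the fusion,
\begin{equation}
\label{predim}
\td(P\cup\sigma P)\ge|P|.
\end{equation}

\begin{claim}
If $\str B_0\prec\str B$ and $P\subseteq B\setminus B_0$ is finite, then $\td(P\cup\sigma P/B_0)\ge|P|$.
\end{claim}

\begin{proof}
Let $t=\td(P\cup\sigma P/B_0)$, and choose a finitely generated subfield $E\subseteq B_0$ with $\td(P\cup\sigma P/E)=t$. No element of $P$ is algebraic over $B_0$, so for every $m$ an elementary extension contains $m$ pairwise disjoint conjugates of $P$ over $B_0$. Applying \eqref{predim} to their union gives $m|P|\le\td(E)+mt$. As $m$ is arbitrary, $|P|\le t$.
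\end{proof}

Fix $n\ge5$ so large that, in $n-2$ independent trials with success probability $1/8$, the probability of fewer than three successes is at most $1/8$. Work in a saturated model. For $c\in B^{n+1}$ let
\[
Z(c)=\{y\in B:\sigma(y)=c_0+c_1y+\dots+c_ny^n\}.
\]
By \eqref{predim}, $Z(c)$ contains at most $n+1$ integers. So it is not cofinite, and hence is finite. Given $n+1$ independent generic elements, interpolation gives $c$ such that $Z(c)$ contains all of them. They are then algebraic over $c$, so $c$ is generic. Thus for generic $c$ the set $Z(c)$ has a fixed size $J\ge n+1$.

Name four independent generic tuples $w_1,\dots,w_4\in B^{n+1}$. Any $u\in B^3$ has rank at most $3$, so before naming it is independent from some $w_j$, and then $w_j+(u,0,\dots,0)$ is generic. We may therefore define
\[
c(u)=w_j+(u,0,\dots,0),\qquad F(u)=Z(c(u)),
\]
where $j$ is least such that this set has exactly $J$ elements. The map $F$ is $\emptyset$-definable in the expanded language. The map $u\mapsto c(u)$ is injective, since the $w_j$ have distinct last coordinates.

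\begin{claim}
$F$ is sparse.
\end{claim}

\begin{proof}
Let $\str B_0\prec\str B$. For an algebraically closed subfield $L\supseteq B_0$, call $y$ an \emph{$L$-point} if $y,\sigma(y)\in L$. We use two observations.
\begin{enumerate}[(a)]
\item If $F(u)$ contains three $L$-points, then $u\in L^3$. Indeed, $u$ is the unique solution of a Vandermonde system over $L$.
\item If $u\neq u'$ are in $L^3$, then every element of $F(u)\cap F(u')$ is an $L$-point. Indeed, it is a root of the non-zero polynomial with coefficients $c(u)-c(u')$, and its image under $\sigma$ is a polynomial in it over $L$.
\end{enumerate}
Suppose $W$ violates Definition \ref{sparse}. Let $P$ be the set of $y\notin B_0$ that belong to $F(u)$ for at least two $u\in W$. For each $y\in P$ fix two such triples $u_y\ne u'_y$. By (a), for $u\in W$ the set $F(u)$ has at most two elements in $B_0$. By the choice of $W$, it has at most one element outside $B_0\cup P$. So $|F(u)\cap P|\ge J-3\ge n-2$, and in particular $P\ne\emptyset$.

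Form a random subset $P'\subseteq P$ by including each element independently with probability $1/8$. Say that $u\in W$ is \emph{missed} if $|F(u)\cap P'|<3$. This has probability at most $1/8$. Let $P''$ consist of $P'$ and all $y\in P$ for which $u_y$ or $u'_y$ is missed. The expected size of $P''$ is at most $\frac38|P|$, so we may fix an outcome with $|P''|\le\frac38|P|$.

Let $L$ be the field-theoretic algebraic closure of $B_0(P''\cup\sigma P'')$. If $y\in P\setminus P''$, then $u_y,u'_y\in L^3$ by (a), so $y$ is an $L$-point by (b). Hence every element of $P$ is an $L$-point, and Claim 1 gives
\[
|P|\le\td(L/B_0)\le2|P''|\le\tfrac34|P|,
\]
a contradiction.
\end{proof}
The language consists of the field operations, $\sigma$ and finitely many constants, so the lemma follows.
\end{proof}

We can now assemble the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $\str D=\str D_{\Z/6\Z}$, constructed over the field of Lemma \ref{exists}. It is strongly minimal by Proposition \ref{sm}, and it interprets a crossed $\Z/6\Z$-cover. By Propositions \ref{nogroup} and \ref{nofield}(i), it is interpretable neither in a strongly minimal group nor in a field of finite Morley rank. A common strongly minimal expansion with a field or a vector space would be a strongly minimal group interpreting $\str D$.

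(2) Take $\str N_{S_3}$, and apply Corollary \ref{asm} and Proposition \ref{nosm}.

(3) Take the structure $\str U$ of Lemma \ref{uc}, and apply Proposition \ref{nofield}(ii).
\end{proof}

We end with two consequences.

\begin{corollary}\leavevmode
\begin{enumerate}[(i)]
\item $\str D$ is not interpretable in any countable strongly minimal theory with DMP.
\item No strongly minimal structure interprets all strongly minimal structures with a finite language.
\end{enumerate}
\end{corollary}

\begin{proof}
By Fact \ref{fusion}, a theory as in (i) expands to a strongly minimal field, so it cannot interpret $\str D$. For (ii), by Proposition \ref{nofield}(ii) a strongly minimal structure interprets $\str D_{\Z/\ell\Z}$ for only finitely many primes $\ell$.
\end{proof}

\end{document}
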